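\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\one}{\mathbf{1}_\Upsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Homogenization of quasilinear hyperbolic systems]{Homogenization of the first initial-boundary value problem for periodic quasilinear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Homogenization, quasilinear hyperbolic systems, nonlinear elastodynamics, lifespan, error estimates.}
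\subjclass[2020]{Primary 35B27. Secondary 35L72, 74Q10}

\begin{abstract}
In a bounded smooth domain $\cO\subset\R^d$, $d\geqslant2$, we study the undamped system
$\rho(x/\e)\partial_t^2u_\e=\dv\partial_FW(x/\e,\nabla u_\e)+f$
with the Dirichlet condition. The density $\rho$ and the energy $W$ are smooth and periodic in $x/\e$. For small $\e$, we prove that a smooth solution exists on every compact time interval on which the effective quasilinear problem has a smooth solution $u_0$. Its gradient is bounded uniformly in $\e$. It differs from $u_0$ by $O(\e)$ in $L_2$, which is sharp, and from the approximation with the nonlinear corrector by $O(\e^{1/p})$ in $W^1_p$. For uniformly convex $W$ (scalar equations, or systems in the plane) the amplitude is arbitrary. For general systems $W$ may be nonconvex; the strain must then be microscopically stable, and the corrector must be small on $\partial\cO$. This includes three-dimensional nonlinear elasticity for strains below a threshold independent of $\e$. The initial data have to be adapted to the medium: for data independent of $\e$, the solution can blow up at a time of order $\e$.
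\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Homogenization of linear waves in periodic media is a classical subject \cite{BeLP}, and error estimates are now available in bounded domains \cite{M,LS}. We establish such a theory for waves of finite amplitude.

\subsection{Problem setting}
Let $\cO\subset\R^d$, $d\geqslant2$, be a bounded domain of class $C^\infty$. Let $W(y,F)$ be a smooth energy density, $\mathbb Z^d$-periodic in $y$, where $F$ is a real $(n\times d)$-matrix. Put $a=\partial_FW$. We consider the problem
\begin{equation}\label{P}
\rho(x/\e)\,\partial_t^2u_\e-\dv a(x/\e,\nabla u_\e)=f,\qquad u_\e|_{\partial\cO}=0 .
\end{equation}
For $n=d$ it describes the motion of a clamped hyperelastic composite. A formal two-scale expansion gives $u_\e\approx u_0+\e\chi(x/\e,\nabla u_0)$, where $\chi(\cdot,F)$ solves a nonlinear problem on the cell and
\begin{equation}\label{P0}
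\overline\rho\,\partial_t^2u_0-\dv a^0(\nabla u_0)=f,\qquad u_0|_{\partial\cO}=0 .
\end{equation}

In contrast with the linear case, it is not clear that $u_\e$ exists on a time interval independent of $\e$. The second derivatives of $u_\e$ are of order $\e^{-1}$, so the usual local theory suggests a lifespan of order $\e$. This can really happen (Proposition~\ref{blow}). Moreover, near $\partial\cO$ there is a layer in which the formal expansion gives the strain with an error of order one. The strain enters the leading coefficients, so this layer is nonlinear.

\subsection{Main results}
Suppose that the body is at rest for $t\leqslant0$ and that \eqref{P0} has a smooth solution for $t\leqslant T$. \textit{The main result} (Theorem~\ref{main}) states that for small $\e$ problem \eqref{P} also has a smooth solution for $t\leqslant T$, and
\begin{gather}
\|\nabla u_\e\|_{L_\infty(\cO)}+\|\partial_t\nabla u_\e\|_{L_\infty(\cO)}\leqslant C,\qquad
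\|u_\e-u_0\|_{L_2(\cO)}\leqslant C\e,\label{i1}\\
\|u_\e-u_0-\e\chi(x/\e,\nabla u_0)\|_{H^1(\cO)}\leqslant C\e^{1/2}.\label{i2}
\end{gather}
The strain and the stress are also approximated pointwise outside the boundary layer. We treat two cases.

(A) The energy is uniformly convex, and $n=1$ or $d=2$. Then nothing is assumed small, and $T$ is any time before the breakdown of $u_0$.

(B) The numbers $n$, $d$ are arbitrary and $W$ need not be convex. The strain $\nabla u_0$ may be large, but it must stay in the range where the cell solution is stable, and the corrector must be small at the points of $\partial\cO$. This covers frame-indifferent elasticity for strains below a fixed threshold.

Starting from rest is a convenient way to adapt the data to the medium. In case (A), and in elasticity below the threshold, \textit{every} smooth solution of \eqref{P0} is a limit of smooth solutions of \eqref{P} (Corollaries~\ref{cauchy} and \ref{elast}). The order $\e$ in \eqref{i1} is exact whenever the corrector is nonzero.

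We do not treat discontinuous coefficients, large boundary strains for nonconvex $W$, or the motion after $u_0$ has formed a shock.

\subsection{Survey}
For linear systems in $\R^d$, operator error estimates were proved by Birman and Suslina \cite{BSu}, and their sharpness was studied by Dorodnyi and Suslina \cite{DSu}. For long times see \cite{DGR}. In a bounded domain, Meshkova \cite{M} obtained the orders $\e$ in $L_2$ and $\e^{1/2}$ in $H^1$ by applying the inverse Laplace transform to resolvent estimates. Her paper is the starting point of ours, but its method is restricted to linear problems. Further rates, with Dirichlet correctors, are due to Lin and Shen \cite{LS}. Brahim-Otsmane, Francfort, and Murat \cite{BFM} showed that linear waves admit the usual corrector only for adapted data.

The static nonlinear theory is well developed. M\"uller \cite{Mu} showed that the one-cell formula can fail for nonconvex $W$. Geymonat, M\"uller, and Triantafyllidis \cite{GMT} studied microscopic bifurcation through the coercivity of the linearized operator; our stability condition is theirs. Correctors, error estimates, and uniform Lipschitz estimates at small strain were obtained by Neukamm and Sch\"affner \cite{NS1,NS2}. For convex energies, large-scale regularity of the equation and of its linearization was developed in \cite{ASm,AFK}.

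The nonlinear dynamic results known to us concern semilinear equations \cite{CS} or equations with the strong damping $-\Delta\partial_tu$ \cite{NNS}. Smooth elastodynamics has been justified in two other singular limits: for atomic lattices \cite{EM,OT,Br} and for thin plates \cite{AMM}. We know of no published justification of \eqref{P0} for the undamped system \eqref{P} in a bounded domain of dimension $d\geqslant2$, even without a rate.

\subsection{Method}
Let $w$ be the difference between $u_\e$ and the first order approximation. The coefficients do not oscillate in time, so we differentiate only in $t$ and recover spatial regularity from the elliptic equation, as in \cite{DH}. As long as $\nabla w$ and $\partial_t\nabla w$ are bounded, all time derivatives of $w$ are $O(\e^{1/2})$ in $H^1$. The boundary layer prevents a better order. An embedding inequality on the scale $\e$ would therefore lose too much to return a bound for $\nabla w$.

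Instead we descend from the scale $1$ to the scale $\e$. If $\nabla w$ is small in the mean on a ball, the coefficients of the equation for $w$ are close in the mean to periodic ones. The estimate of Avellaneda and Lin \cite{AL} then controls $\nabla w$ on a smaller ball. Comparisons of this kind go back to \cite{AL,CP} and were used for nonlinear elliptic equations in \cite{ASm,AFK,NS2}. The point here is that the bound reached on the scale $\e$ does not depend on the a priori bounds, because these enter only with a positive power of $\e$. The boundary layer never has to be constructed.

For the $L_2$-estimate we use duality, as in the linear elliptic case \cite{Su}. The new term is quadratic in $\nabla w$. We show that $\e^{-1}|\nabla w|^2dx$ grows like a surface measure, so this term is controlled by a trace inequality.

\subsection{Plan of the paper}
Section~\ref{S1} introduces the effective operator and collects the elliptic estimates. The main theorem and its consequences are given in Section~\ref{S2}. The theorem is proved in Section~\ref{S3}.

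\subsection{Notation}
We write $\T^d=\R^d/\mathbb Z^d$. For a function $\Phi$ on $\T^d$, $\overline\Phi$ is its mean value and $\Phi^\e(x)=\Phi(x/\e)$. The space of real $(n\times d)$-matrices is $\M$, and $F_i$ is the $i$th column of $F$. Repeated spatial indices are summed. The norm in $L_p(\cO)$ is $\|\cdot\|_p$. Put $\dd(x)=\operatorname{dist}(x,\partial\cO)$. For $x\in\overline\cO$, let $\cO_r(x)=\cO\cap B_r(x)$ and
\[
[Z]_{x,r}=\Bigl(\frac1{|B_r|}\int_{\cO_r(x)}|Z|^2\Bigr)^{1/2},\qquad
\|Z\|_{\alpha,\e;U}=\sup_U|Z|+\e^\alpha\!\!\sup_{\substack{x,x'\in U\\0<|x-x'|\leqslant\e}}\!\!\frac{|Z(x)-Z(x')|}{|x-x'|^\alpha}.
\]
We omit $U$ if $U=\cO$.

A \textit{tensor} is a symmetric linear map of $\M$. A tensor field $B$ is \textit{$\kappa$-coercive on $U$} if $|B|\leqslant\kappa^{-1}$ and $\int_UB\nabla z\cdot\nabla z\geqslant\kappa\int_U|\nabla z|^2$ for all $z\in H^1_0(U;\R^n)$. For continuous $B$ this implies \textit{strong ellipticity}: $B\xi\cdot\xi\geqslant\kappa|\xi|^2$ for all $\xi$ of rank one.

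\section{The effective operator. Estimates for the elliptic Dirichlet problem}\label{S1}

\subsection{The cell problem}
Let $\rho\in C^\infty(\T^d)$, $\rho>0$, and $W\in C^\infty(\T^d\times\M)$. Put $a=\partial_FW$, $a'=\partial^2_FW$, and assume that $a(y,0)=0$. For $F\in\M$, the cell problem for $\chi(\cdot,F):\T^d\to\R^n$ is
\begin{equation}\label{cell}
\dv_ya(y,P(y,F))=0,\qquad P(y,F):=F+\nabla_y\chi(y,F),\qquad\overline{\chi(\cdot,F)}=0 .
\end{equation}

\begin{condition}[stability]\label{stab}
The set $\cK\subset\M$ is compact and contains $0$. For $F$ in a neighborhood of $\cK$, problem \eqref{cell} has a solution $\chi(y,F)$ which is smooth in $(y,F)$, and $\chi(\cdot,0)=0$. There is $\kappa\in(0,1]$ such that $g_F(y):=a'(y,P(y,F))$ is $\kappa$-coercive on $\R^d$ for all $F\in\cK$.
\end{condition}

\begin{condition}[convexity]\label{conv}
Either $n=1$ or $d=2$, and for all $y,F,\xi$
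\[
\kappa|\xi|^2\leqslant a'(y,F)\xi\cdot\xi\leqslant\kappa^{-1}|\xi|^2,\qquad|\nabla_ya(y,F)|\leqslant\kappa^{-1}(1+|F|).
\]
\end{condition}

Condition~\ref{stab} is assumed throughout. We check below that Condition~\ref{conv} implies it for every compact $\cK\ni0$. A constant is called \textit{structural} if it depends only on $W$, $\rho$, $\chi$, $\cK$, $\kappa$, and $\cO$. Such constants are denoted by $\fC$. We fix a small $r_\cO>0$ such that $\partial\cO$ is a smooth graph in each ball of radius $4r_\cO$ centered on it, and we assume that $2\e\leqslant r_\cO$.

\subsection{The effective operator}
The effective stress and the effective tensor are
\[
a^0(F)=\int_{\T^d}a(y,P(y,F))\,dy,\qquad g^0(F)=\partial_Fa^0(F).
\]
Differentiating \eqref{cell} in $F$, we see that $\partial_F\chi$ is the corrector of the linear operator $-\dv g_F\nabla$, and that $g^0(F)$ is its effective tensor. Hence $g^0(F)$ is symmetric and strongly elliptic, uniformly for $F\in\cK$; see \cite[\S1.2]{Sh}.

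Let $\phi_i$ be the periodic solution of $\Delta_y\phi_i=a_i(y,P)-a^0_i$ with zero mean value, and put $\Sigma_{ik}=\partial_{y_k}\phi_i-\partial_{y_i}\phi_k$. By \eqref{cell}, $\partial_{y_k}\phi_k=0$. So $\Sigma$ is smooth in $(y,F)$ and
\begin{equation}\label{Sigma}
a_i(y,P(y,F))-a_i^0(F)=\partial_{y_k}\Sigma_{ik}(y,F),\qquad\Sigma_{ik}=-\Sigma_{ki}.
\end{equation}
We also fix a smooth periodic vector field $b$ with $\dv b=\rho-\overline\rho$.

\subsection{Estimates on the scale of the period}

\begin{lemma}\label{micro}
Let $u\in C^2(\overline\cO;\R^n)$, $u|_{\partial\cO}=0$, and $\e\|\dv a(x/\e,\nabla u)\|_\infty\leqslant1$.

\noindent$1^\circ$. Under Condition~\textnormal{\ref{conv}}, suppose that $[\nabla u]_{x,2\e}\leqslant L$ for all $x$. Then $\|\nabla u\|_{\alpha,\e}\leqslant\fC$, where $\alpha\in(0,1/2]$ and $\fC$ depend only on $W$, $\cO$, and $L$.

\noindent$2^\circ$. There is a structural $\mu_1\in(0,1]$ with the following property. Suppose that for every $x$ there is $F\in\cK$ such that $|\nabla u-P(\cdot/\e,F)|\leqslant\mu_1$ on $\cO_{2\e}(x)$. Then $\|\nabla u\|_{1/2,\e}\leqslant\fC$.
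\end{lemma}

\begin{proof}
Put $U(y)=\e^{-1}(u(\e y)-c)$. In an interior ball we take for $c$ the mean value of $u$; near the boundary we take $c=0$. Then $\dv a(y,\nabla U)=q$ with $|q|\leqslant1$, in a domain of unit size with uniformly smooth boundary part. The norm of $U$ in $H^1$ is bounded.

$1^\circ$. For $n=1$, the claim is the classical local $C^{1,\alpha}$-estimate up to the boundary; see \cite[Chapter~IV]{LaU} and \cite[Theorem~1]{Li}. Let $d=2$. Flattening the boundary preserves the form of Condition~\ref{conv}. Difference quotients give a local $H^2$-bound, so $\nabla U$ is bounded in every $L_p$, $p<\infty$. The tangential derivative $z=\partial_1U$ vanishes on the flat boundary and satisfies $\dv(a'\nabla z)=\dv H$ with $|H|\leqslant\fC(1+|\nabla U|)$. By the Meyers estimate, $\nabla z$ is bounded in $L_p$ for some $p>2$. The equation gives the same bound for $\partial_2^2U$. It remains to use the embedding $W^2_p\subset C^{1,1-2/p}$.

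$2^\circ$. Now $U$ and $\nabla U$ are bounded. The equation reads $a'(y,\nabla U):\nabla^2U=q_1$ with bounded $q_1$, and $|a'(y,\nabla U)-g_F(y)|\leqslant\fC\mu_1$. Let $\zeta$ be a cut-off function and $p=2d$. The $W^2_p$-estimate for the Dirichlet problem for the smooth strongly elliptic operator $g_F:\nabla^2$ (see \cite{ADN}) gives
$\|\nabla^2(\zeta U)\|_{L_p}\leqslant\fC\mu_1\|\nabla^2(\zeta U)\|_{L_p}+\fC$.
For small $\mu_1$ the first term is absorbed, and $W^2_{2d}\subset C^{1,1/2}$.
\end{proof}

The proof of $1^\circ$ applies to weak solutions. Under Condition~\ref{conv}, problem \eqref{cell} has a unique weak solution for every $F$. This solution is therefore in $C^{1,\alpha}$, and it is smooth by the Schauder theory. The implicit function theorem in H\"older spaces gives smoothness in $F$. Thus Condition~\ref{stab} holds for every compact $\cK\ni0$.

Next, consider the linear problem
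\begin{equation}\label{lin}
-\dv B\nabla z=\dv H+q\quad\text{in }\cO,\qquad z\in H^1_0(\cO;\R^n).
\end{equation}
If $B$ is strongly elliptic with constant $\kappa/2$ and $\|B\|_{\alpha,\e}\leqslant L$, the rescaled Schauder estimate (see \cite{Gia}) gives
\begin{equation}\label{Sch}
\|\nabla z\|_{\alpha,\e;\cO_\e(x)}\leqslant\fC\bigl([\nabla z]_{x,2\e}+\|H\|_{\alpha,\e;\cO_{2\e}(x)}+\e\|q\|_\infty\bigr).
\end{equation}
Here $\fC$ also depends on $\alpha$ and $L$.

\subsection{Estimates on large scales}
The following theorem is due to Avellaneda and Lin \cite{AL}. For the coercivity assumption used here, see \cite[Chapters~3 and 4]{Sh}.

\begin{theorem}\label{ALth}
Let $F\in\cK$, $x\in\overline\cO$, and $r\leqslant r_\cO$. Let $z\in H^1_0(\cO;\R^n)$ satisfy $\dv g_F^\e\nabla z=0$ in $\cO_r(x)$. Then $|\nabla z|\leqslant\fC[\nabla z]_{x,r}$ on $\cO_{r/2}(x)$.
\end{theorem}

From now on, $\sigma:=1/(4d)$.

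\begin{lemma}\label{step}
There are structural $\theta\in(0,1/4)$ and $\gamma>0$ with the following property. Let $r\leqslant r_\cO$, let $B$ be $(\kappa/2)$-coercive on $\cO_r(x)$, and let $[B-g_F^\e]_{x,r}\leqslant\gamma$ for some $F\in\cK$. Then every solution of \eqref{lin} satisfies
\[
[\nabla z]_{x,\theta r}\leqslant\tfrac12\theta^{-\sigma}[\nabla z]_{x,r}+\fC\bigl([H]_{x,r}+r[q]_{x,r}\bigr).
\]
\end{lemma}

\begin{proof}
We omit $x$. Let $z'\in z+H^1_0(\cO_r)$ solve $\dv B\nabla z'=0$ in $\cO_r$. By coercivity,
\[
[\nabla(z-z')]_r\leqslant\fC([H]_r+r[q]_r),\qquad[\nabla z']_r\leqslant\fC[\nabla z]_r .
\]
Coercivity also gives the Caccioppoli inequality, in the interior and at $\partial\cO$. Hence, by Gehring's lemma \cite[Chapter~V]{Gia}, $(r^{-d}\int_{\cO_{r/2}}|\nabla z'|^p)^{1/p}\leqslant\fC[\nabla z]_r$ for a structural $p>2$.

Let $z''\in z'+H^1_0(\cO_{r/2})$ solve $\dv g_F^\e\nabla z''=0$ in $\cO_{r/2}$. Then $[\nabla z'']_{r/2}\leqslant\fC[\nabla z]_r$. Since $B-g^\e_F$ is bounded, the H\"older inequality gives
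\[
[\nabla(z'-z'')]_{r/2}\leqslant\fC[(B-g_F^\e)\nabla z']_{r/2}\leqslant\fC\gamma^{1-2/p}[\nabla z]_r .
\]
Applying Theorem~\ref{ALth} to $z''$, we obtain
\[
[\nabla z]_{\theta r}\leqslant\fC\bigl(1+\theta^{-d/2}\gamma^{1-2/p}\bigr)[\nabla z]_r+\fC\theta^{-d/2}([H]_r+r[q]_r)
\]
with $\fC$ independent of $\theta$ and $\gamma$. Choose $\theta$ so that $4\fC\leqslant\theta^{-\sigma}$, and then $\gamma$ so that $\theta^{-d/2}\gamma^{1-2/p}\leqslant1$.
\end{proof}

\section{Problem setting. Main results}\label{S2}

\subsection{The first initial-boundary value problem}
Let $f$ be smooth on $\overline\cO\times(-\infty,T]$ and vanish for $t\leqslant0$. We look for the solution of \eqref{P} which vanishes for $t\leqslant0$. We assume that \eqref{P0} has a solution
\begin{equation}\label{u0}
u_0\in C^\infty(\overline\cO\times(-\infty,T];\R^n),\qquad u_0=0\ \text{ for }t\leqslant0,\qquad\nabla u_0(x,t)\in\cK .
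\end{equation}
The predicted microscopic strain and the size of the corrector on the boundary are
\[
P_\e(x,t)=P(x/\e,\nabla u_0(x,t)),\qquad
\delta=\max_{x\in\partial\cO,\ t\leqslant T}\|\chi(\cdot,\nabla u_0(x,t))\|_{C^1(\T^d)} .
\]

We use the classical local theory \cite{DH,Ko} in the following form. Fix $\e$. Suppose that the Cauchy data $(\varphi,\psi)$ are smooth and satisfy the compatibility conditions of all orders, and that $a'(x/\e,\nabla\varphi)$ is strongly elliptic on $\overline\cO$. Then \eqref{P} has a unique smooth solution on a short time interval. The same is true for \eqref{P0}.

\subsection{The main theorem}

\begin{theorem}\label{main}
Under Condition~\textnormal{\ref{stab}}, there is a structural $\delta_*>0$ with the following property. Let $u_0$ satisfy \eqref{P0} and \eqref{u0}. Assume that
\[
\textnormal{(A)}\ \ \text{Condition~\textnormal{\ref{conv}} holds,}\qquad\text{or}\qquad\textnormal{(B)}\ \ \delta\leqslant\delta_* .
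\]
Then there is $\e_0>0$ such that, for $0<\e\leqslant\e_0$, problem \eqref{P} has a unique smooth solution on $\overline\cO\times(-\infty,T]$ vanishing for $t\leqslant0$. For all $t\leqslant T$, $j\geqslant0$, and $2\leqslant p<\infty$ we have
\begin{gather}
\|\partial_t^j\nabla u_\e\|_\infty\leqslant C_j,\label{m1}\\
\|u_\e-u_0\|_2\leqslant C\e,\label{m2}\\
\bigl\|\partial_t^j\bigl(u_\e-u_0-\e\chi(x/\e,\nabla u_0)\bigr)\bigr\|_{W^1_p(\cO)}\leqslant C_{j,p}\,\e^{1/p},\label{m3}\\
\|a(x/\e,\nabla u_\e)-a(x/\e,P_\e)\|_p\leqslant C_p\,\e^{1/p},\label{m4}\\
|\nabla u_\e-P_\e|+|a(x/\e,\nabla u_\e)-a(x/\e,P_\e)|\leqslant C\Bigl(\frac{\e}{\e+\dd(x)}\Bigr)^{1/3}.\label{m5}
\end{gather}
The number $\e_0$ and each of the constants depend only on the structural data, $T$, the indices shown, and bounds for finitely many derivatives of $u_0$.
\end{theorem}

The proof is given in Section~\ref{S3}. In case (A), the theorem shows that the lifespans $T_\e$ and $T_0$ of the smooth solutions of \eqref{P} and \eqref{P0} satisfy $\liminf_{\e\to0}T_\e\geqslant T_0$. In case (B), the proof shows that $\|\nabla u_\e-P_\e\|_\infty$ is as small as we wish if $\delta_*$ and $\e_0$ are small enough. So $W$ need only be defined near the range of $P$.

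\subsection{Nonzero initial data}

\begin{corollary}\label{cauchy}
Under Condition~\textnormal{\ref{conv}}, let $u_0$ be any smooth solution of \eqref{P0} on $\overline\cO\times[0,T]$. Then for small $\e$ problem \eqref{P}, with the same $f$, has a smooth solution on $\overline\cO\times[0,T]$ satisfying \eqref{m1}--\eqref{m5}.
\end{corollary}

\begin{proof}
Extend $u_0$ smoothly to $t<0$ so that it vanishes on $\partial\cO$ and for $t\leqslant-1$. Define $f$ for $t<0$ by \eqref{P0}. Apply Theorem~\ref{main} with the initial time $-1$ and a large ball $\cK$.
\end{proof}

For weak solutions it is enough to adapt the data in the energy norm.

\begin{corollary}
In the setting of Corollary~\textnormal{\ref{cauchy}}, let $U\in L_\infty((0,T);H^1_0)$, $\partial_tU\in L_\infty((0,T);L_2)$, be a weak solution of \eqref{P}. Assume that its energy $\mathcal E=\int_\cO(\frac12\rho^\e|\partial_tU|^2+W(x/\e,\nabla U))$ satisfies $\mathcal E(t)\leqslant\mathcal E(0)+\int_0^t\!\int_\cO f\cdot\partial_tU$. Put
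\[
D(t)=\|\partial_t(U-u_0)\|_2+\|U-u_0-\e\chi(x/\e,\nabla u_0)\|_{H^1(\cO)} .
\]
Then $D(t)\leqslant C(D(0)+\e^{1/2})$ for almost all $t\in(0,T)$.
\end{corollary}

\begin{proof}
We use the relative energy of Dafermos \cite{Da}. Let $u_\e$ be the solution from Corollary~\ref{cauchy} and $z=U-u_\e$. Omitting the argument $x/\e$, put
\[
\mathcal H=\int_\cO\bigl(\tfrac12\rho|\partial_tz|^2+W(\nabla U)-W(\nabla u_\e)-a(\nabla u_\e)\cdot\nabla z\bigr).
\]
This is equivalent to $\|\partial_tz\|_2^2+\|\nabla z\|_2^2$. Test the equation for $U$ with $\partial_tu_\e$, and use the equation for $u_\e$ and the energy inequality. We get
\[
\mathcal H(t)\leqslant\mathcal H(0)+\int_0^t\!\!\int_\cO\partial_t\nabla u_\e\cdot\bigl(a(\nabla U)-a(\nabla u_\e)-a'(\nabla u_\e)\nabla z\bigr).
\]
By \eqref{m1}, the integrand is at most $C|\nabla z|^2$. The Gronwall lemma and \eqref{m3} complete the proof.
\end{proof}

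\subsection{Nonlinear elasticity}
Let $n=d$ and let $u$ be the displacement. The next statement applies to any smooth frame-indifferent energy with a stress-free reference state and positive elastic moduli.

\begin{corollary}\label{elast}
Let $W$ be smooth near $\T^d\times\{0\}$. Assume that $a(y,0)=0$ and $a'(y,0)\xi\cdot\xi\geqslant c|\xi+\xi^{T}|^2$ with $c>0$. Then there is $\delta_1>0$, depending only on $W$, $\rho$, and $\cO$, such that the following holds. The conclusion of Theorem~\textnormal{\ref{main}} is true for every motion from rest with $|\nabla u_0|<\delta_1$. The conclusion of Corollary~\textnormal{\ref{cauchy}} is true for every smooth solution with $|\nabla u_0|<\delta_1$ on $\overline\cO\times[0,T]$.
\end{corollary}

\begin{proof}
By Korn's inequality, $a'(\cdot,0)$ is coercive on $\R^d$ and on periodic functions with zero mean value. The implicit function theorem gives $\chi$ for small $F$, with $\|\chi(\cdot,F)\|_{C^1}\leqslant\fC|F|$. Coercivity persists, so Condition~\ref{stab} holds for a small ball $\cK$. Hence (B) holds if $\delta_1$ is small. For the last assertion, extend $u_0$ to a short interval of negative times and multiply by a cut-off function of $t$. This preserves the inequality $|\nabla u_0|<\delta_1$.
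\end{proof}

\subsection{Sharpness of the results}

\begin{proposition}
In Theorem~\textnormal{\ref{main}}, suppose that $\chi(\cdot,\nabla u_0(x_0,t))\not\equiv0$ for some $x_0\in\cO$ and $t$. Then $\liminf_{\e\to0}\e^{-1}\|u_\e(\cdot,t)-u_0(\cdot,t)\|_2>0$.
\end{proposition}

\begin{proof}
Let $0\leqslant\zeta\in C_0^\infty(\cO)$, $\zeta(x_0)>0$, and $\Xi=\zeta\,(\nabla_y\chi)(x/\e,\nabla u_0)$. By \eqref{m3}, the integral $\int_\cO\nabla(u_\e-u_0)\cdot\Xi$ tends to $\int_\cO\int_{\T^d}\zeta|\nabla_y\chi|^2>0$. Integration by parts bounds the same integral by $C\e^{-1}\|u_\e-u_0\|_2$.
\end{proof}

In the linear case, data that are not adapted only spoil the corrector \cite{BFM}. Here they can destroy the solution.

\begin{proposition}\label{blow}
Let $n=1$, $\rho=1$, $f=0$. There exist $W$ satisfying Condition~\textnormal{\ref{conv}}, $\varphi\in C_0^\infty(\cO)$, and $\tau_*>0$ with the following property. For small $\e$, problem \eqref{P} with the Cauchy data $(\varphi,0)$ has no solution of class $C^2$ on $\overline\cO\times[0,\e\tau_*]$. Problem \eqref{P0} with these data has a smooth solution on some interval $[0,T]$.
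\end{proposition}

\begin{proof}
The last assertion follows from the local theory. Let $S$ be smooth with $S(0)=0$, $1\leqslant S'\leqslant2$, and $S''>0$. Let $\zeta\in C_0^\infty(0,4)$ equal $1$ on $[1,3]$. Put $q(y_1)=s\cos2\pi y_1$, where $0<s\leqslant1/4$ and $s|\zeta'|\leqslant1/2$. Define $W$ by
\[
a_1(y,F)=S\bigl(F_1+q(y_1)\zeta(F_1)\bigr),\qquad a_i(y,F)=F_i\quad(i\geqslant2).
\]
Then $1/2\leqslant a'\leqslant3$, and Condition~\ref{conv} holds. Let $\varphi=2x_1$ in a ball $B_r(x_0)\subset\cO$.

Consider the one-dimensional equation $V_{\tau\tau}=(S(V_y))_y$ with $V(y,0)=2y+\int_0^yq$ and $V_\tau(y,0)=0$. The Riemann invariants show that $|V_y-2|\leqslant s$. The equation is genuinely nonlinear, and $V_y(\cdot,0)$ is periodic and nonconstant. By Lax's theorem \cite{Lax}, the second derivatives of $V$ become unbounded at a finite time $\tau_*$.

The function $U=V-\int_0^yq$ satisfies $U_y\in[1,3]$, so $a_1(y,U_y)=S(V_y)$. Hence $\e U(x_1/\e,t/\e)$ solves the equation in \eqref{P} with the data $(2x_1,0)$. By the finite speed of propagation, any $C^2$-solution coincides with it for $|x-x_0|<r-2t$, $t<\e\tau_*$. For small $\e$ this region contains a full period at each time, which is a contradiction.
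\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

We write $a(\xi)$ for $a(x/\e,\xi)$, and similarly for $a'$. Constants $C$ may depend on the structural data, $T$, $u_0$, and the indices $j,p$. Constants $C_M$ may depend, in addition, on the numbers $\mu$ and $M$ introduced in \eqref{boot}. The constants $\fC$ and $C$ do \textit{not} depend on $\mu$ and $M$. We impose finitely many smallness conditions on $\e$, which may involve all these quantities. Note that $\delta\leqslant\fC$.

\subsection{The first order approximation}
Let $\eta_\e=\eta(\dd/\e)$, where $\eta$ is smooth, $\eta=0$ on $[0,1/2]$, and $\eta=1$ on $[1,\infty)$. Put
\[
v=u_0+\e\eta_\e\chi(x/\e,\nabla u_0),\qquad\Upsilon=\{x\in\cO:\dd(x)<\e\},\qquad\omega=\e+\one .
\]
For $\e\leqslant r\leqslant R:=\operatorname{diam}\cO$ we have $[\omega]_{x,r}\leqslant\fC(\e/r)^{1/2}$. Also $\|\omega\|_p\leqslant C\e^{1/p}$. Next,
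\[
\nabla v-P_\e=(\eta_\e-1)\nabla_y\chi+\e\chi\otimes\nabla\eta_\e+\e\eta_\e\,\partial_F\chi\,\nabla^2u_0 .
\]
Hence $Z=\nabla v-P_\e$ satisfies
\begin{equation}\label{Z}
|Z|\leqslant\fC\delta\one+C\e,\qquad|\partial_t^jZ|+\e|\nabla\partial_t^jZ|\leqslant C\omega .
\end{equation}
In particular, $\|\nabla v\|_{1/2,\e}\leqslant\fC$ for small $\e$.

Let $u=u_\e$ be a smooth solution of \eqref{P} for $t\leqslant\tau$, where $\tau\in[0,T]$, vanishing for $t\leqslant0$. Put $w=u-v$ and $w_j=\partial_t^jw$. These functions vanish on $\partial\cO$ and for $t\leqslant0$. By \eqref{Sigma},
\[
a_i(P_\e)-a^0_i(\nabla u_0)=\e\partial_k\bigl(\Sigma_{ik}(x/\e,\nabla u_0)\bigr)-\e\,\partial_F\Sigma_{ik}\,\partial_k\nabla u_0 .
\]
The first term on the right is divergence free. Since $\rho^\e-\overline\rho=\e\dv b^\e$, equations \eqref{P} and \eqref{P0} give
\begin{equation}\label{weq}
\rho^\e w_2-\dv\bigl(a(\nabla u)-a(\nabla v)\bigr)=\dv G+h,
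\end{equation}
where the columns of $G$ and the vector $h$ are
\[
a_i(\nabla v)-a_i(P_\e)-\e\,\partial_F\Sigma_{ik}\,\partial_k\nabla u_0-\e b_i^\e\partial_t^2u_0,\qquad
h=\e(\nabla\partial_t^2u_0)b^\e-\rho^\e\partial_t^2(v-u_0).
\]
Thus $Z=G$ also satisfies \eqref{Z}, and $|\partial_t^jh|\leqslant C\e$. Both $G$ and $h$ vanish for $t\leqslant0$.

Put $B_0=\int_0^1a'(\nabla v+s\nabla w)\,ds$ and $B_j=A:=a'(\nabla u)$ for $j\geqslant1$. Differentiating \eqref{weq} in $t$, we obtain
\begin{equation}\label{wj}
-\dv B_j\nabla w_j=\dv G_j+q_j,\qquad q_j:=\partial_t^jh-\rho^\e w_{j+2},\qquad j\geqslant0 .
\end{equation}
Here $G_0=G$, and $G_j=\partial_t^j(G+a(\nabla u)-a(\nabla v))-A\nabla w_j$ for $j\geqslant1$. By the chain rule, $G_j-\partial_t^jG$ is a finite sum of terms
\begin{equation}\label{terms}
\Phi[\nabla w]\qquad\text{and}\qquad\Phi[\nabla w_{i_1},\dots,\nabla w_{i_k}],\quad k\geqslant1,\quad1\leqslant i_l<j,\quad\textstyle\sum_li_l\leqslant j .
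\end{equation}
The multilinear forms $\Phi$ are smooth functions of $x/\e$, $\nabla w$, and the time derivatives of $\nabla v$ of order at most $j$. Note also that
\begin{equation}\label{dG}
\partial_tG_j=G_{j+1}-(\partial_tA)\nabla w_j,\qquad j\geqslant1 .
\end{equation}

\subsection{The a priori assumption. Energy estimates}\label{ssE}
In this subsection and the next one we assume that
\begin{equation}\label{boot}
\|\nabla w\|_\infty\leqslant\mu,\qquad\|\nabla w_1\|_\infty\leqslant M\qquad\text{for }t\leqslant\tau .
\end{equation}
In case (B), we take $\mu\leqslant1$. Our aim is to choose $\mu$ and $M$ so that, for small $\e$, \eqref{boot} implies the same bounds with $\mu/2$ and $M/2$.

Fix $x\in\overline\cO$ and $t$, and let $F=\nabla u_0(x,t)$. By \eqref{Z}, on $\cO_r(x)$ we have
\begin{align}
|\nabla v-P(\cdot/\e,F)|&\leqslant\fC\delta\one+C(r+\e),\label{cl0}\\
|B_j-g_F^\e|&\leqslant\fC_0(|\nabla w|+\delta\one)+C_0(r+\e).\label{cl}
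\end{align}
In case (A), \eqref{cl} holds for any $\mu$, because $a'$ is bounded and locally Lipschitz and $P$ is bounded. In case (B), all arguments of $a'$ lie in a structural compact set.

Fix $r_0\leqslant r_\cO$ with $8C_0r_0\leqslant\min\{\gamma,\kappa\}$, and let $\e\leqslant r_0$. In case (B), fix any positive $\mu\leqslant\min\{\mu_1/2,\kappa/(8\fC_0)\}$ and require $\fC_0\delta_*\leqslant\kappa/8$. Then, in both cases,
\begin{equation}\label{coer}
B_j\ \text{ is $(\kappa/2)$-coercive on }\cO_{r_0}(x)\text{ for every }x .
\end{equation}
A partition of unity with $\sum\zeta_k^2=1$ yields the G\aa rding inequality
\begin{equation}\label{Gar}
\int_\cO A\nabla z\cdot\nabla z\geqslant\tfrac\kappa2\|\nabla z\|_2^2-C\|z\|_2^2,\qquad z\in H^1_0(\cO;\R^n).
\end{equation}

\begin{lemma}\label{energy}
Under \eqref{boot}, for all $j\geqslant0$, $2\leqslant p<\infty$, and $t\leqslant\tau$ we have
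\begin{equation}\label{Lp}
\|\nabla w_j\|_p\leqslant C_M\e^{1/p},\qquad\|w_j\|_\infty+\|q_j\|_\infty\leqslant C_M\e^{2\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
For a smooth function $z$ on $(-\infty,t]$ vanishing on $(-\infty,0]$, the Gagliardo--Nirenberg inequality \cite{Ni} reads
\begin{equation}\label{GN}
\|\partial_t^lz\|_{L_{2m/l}}\leqslant c_m\|z\|_{L_\infty}^{1-l/m}\|\partial_t^mz\|_{L_2}^{l/m},\qquad0\leqslant l\leqslant m .
\end{equation}
The constant is independent of $t$, since the inequality is invariant under translation. We apply it for each fixed $x$.

Consider a term in \eqref{terms} with $k\geqslant2$. Take $z=\nabla w_1$ and $m=\sum(i_l-1)\leqslant j-2$. By \eqref{GN} and the H\"older inequality, the $L_2$-norm in time of this term is at most $C_M\|\nabla w_{m+1}\|_{L_2(0,t)}$. The other terms are linear. So, with $Q_t=\cO\times(0,t)$,
\begin{equation}\label{Gj}
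\|G_j\|^2_{L_2(Q_t)}\leqslant C_M\Bigl(\e+\sum_{i<j}\|\nabla w_i\|^2_{L_2(Q_t)}\Bigr).
\end{equation}

Fix $j\geqslant1$. Put $E(t)=\|w_{j+1}\|_2^2+\|\nabla w_j\|_2^2$ and $I(t)=\e+\int_0^tE$. Integration in time gives $\|w_j(t)\|_2^2+\sum_{i<j}\|\nabla w_i(t)\|_2^2\leqslant CI(t)$. Since $|\partial_tA|\leqslant C_M$, relations \eqref{dG} and \eqref{Gj} imply
\[
\|G_j(t)\|_2^2\leqslant T\|\partial_tG_j\|^2_{L_2(Q_t)}\leqslant C_MI(t).
\]
Multiply \eqref{wj} by $w_{j+1}$ and integrate over $Q_t$. As $A$ is symmetric, we get
\begin{multline*}
\int_\cO\bigl(\tfrac12\rho^\e|w_{j+1}|^2+\tfrac12A\nabla w_j\cdot\nabla w_j+G_j\cdot\nabla w_j\bigr)(t)\\
=\int_{Q_t}\bigl(\tfrac12(\partial_tA)\nabla w_j\cdot\nabla w_j+\partial_tG_j\cdot\nabla w_j+\partial_t^jh\cdot w_{j+1}\bigr).
\end{multline*}
By \eqref{Gar} and the preceding bounds, $E\leqslant C_MI$. The Gronwall lemma gives $E\leqslant C_M\e$. This proves the first estimate in \eqref{Lp} for $p=2$ and all $j\geqslant0$.

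Now apply \eqref{GN} to $z=\nabla w$. For $m\geqslant j\geqslant1$ and $p=2m/j$ we obtain
\[
\int_{Q_\tau}|\nabla w_j|^p\leqslant C_M\int_{Q_\tau}|\nabla w_m|^2\leqslant C_M\e .
\]
By interpolation, the left side is at most $C_M\e$ for all $p\in[2,\infty)$. Since $\nabla w_j(t)=\int_0^t\nabla w_{j+1}$, the first estimate in \eqref{Lp} follows. The second follows from the embedding $W^1_{2d}\subset L_\infty$, because $2\sigma=1/(2d)$.
\end{proof}

\subsection{Uniform estimates of the gradient}\label{ssG}
Fix $t\leqslant\tau$ and put $r_k=\theta^kr_0$. For $s>0$ let
\[
\langle Z\rangle_s=\sup\{r^s[Z]_{x,r}:x\in\overline\cO,\ \e\leqslant r\leqslant R\}.
\]

\textit{Step 1. Descent to the scale $\e$.}
Fix $x$, let $F=\nabla u_0(x,t)$, and put $\psi_k=(r_k/\e)^\sigma[\nabla w]_{x,r_k}$. By \eqref{Lp}, $\psi_0\leqslant C_M\e^\sigma$. Suppose that $r_k\geqslant\e$ and
\begin{equation}\label{close}
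[B_j-g_F^\e]_{x,r_k}\leqslant\gamma\qquad\text{for all }j .
\end{equation}
Apply Lemma~\ref{step} to \eqref{wj} with $j=0$. Using \eqref{Z} for $G$ and \eqref{Lp} for $q_0$, we get
\[
\psi_{k+1}\leqslant\tfrac12\psi_k+\fC\delta(\e/r_k)^{1/2-\sigma}+C_M\e^\sigma\leqslant\tfrac12\psi_k+\tfrac12L,\qquad L:=\fC\delta+C_M\e^\sigma .
\]
The constants in $L$ can be chosen so that $\psi_0\leqslant L$. For small $\e$ we have $L\leqslant\fC$.

Conversely, if $\psi_k\leqslant L$, then \eqref{cl} gives
\[
[B_j-g^\e_F]_{x,r_k}\leqslant\fC(\e/r_k)^\sigma+\gamma/4 .
\]
Hence there is a \textit{structural} $K\geqslant2$ such that $\psi_k\leqslant L$ implies \eqref{close} whenever $r_k\geqslant K\e$. Assume that $K\e\leqslant r_0$. By induction, both $\psi_k\leqslant L$ and \eqref{close} hold for all $r_k\geqslant K\e$.

Every $r\in[\e,r_0]$ satisfies $r\leqslant r_k\leqslant K\theta^{-1}r$ for one of these $r_k$. For $r\geqslant r_0$ we use \eqref{Lp}. Thus, for small $\e$,
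\begin{equation}\label{desc}
[\nabla w]_{x,2\e}\leqslant\fC\delta+C_M\e^\sigma,\qquad\langle\nabla w\rangle_\sigma\leqslant C\e^\sigma .
\end{equation}

\textit{Step 2. The bound for $\nabla w$.}
By \eqref{Lp}, $\dv a(\nabla u)=\rho^\e\partial_t^2u-f$ is bounded by $C_M$, which is at most $\e^{-1}$ for small $\e$. In case (A), \eqref{desc} gives $[\nabla u]_{x,2\e}\leqslant\fC$, and Lemma~\ref{micro}($1^\circ$) applies. In case (B), \eqref{boot} and \eqref{cl0} show that Lemma~\ref{micro}($2^\circ$) applies if $\delta_*$ and $\e$ are small. In both cases
\begin{equation}\label{Ho0}
\|\nabla w\|_{\alpha,\e}\leqslant\fC_1,\qquad\|B_j\|_{\alpha,\e}\leqslant\fC,
\end{equation}
with structural $\alpha$ and $\fC_1$. In case (A), we now put $\mu=2\fC_1$.

In case (B), \eqref{desc} and \eqref{Ho0} give, for $0<s\leqslant1$,
\[
|\nabla w(x)|\leqslant\fC[\nabla w]_{x,s\e}+\fC_1s^\alpha\leqslant\fC s^{-d/2}(\delta+C_M\e^\sigma)+\fC_1s^\alpha .
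\]
Choose $s$ with $\fC_1s^\alpha\leqslant\mu/4$. Then choose $\delta_*$ with $\fC s^{-d/2}\delta_*\leqslant\mu/8$. These choices are structural. Thus, in both cases, $\|\nabla w\|_\infty\leqslant\mu/2$ for small $\e$.

\textit{Step 3. Time derivatives.}
By \eqref{coer} and \eqref{close}, Lemma~\ref{step} applies to \eqref{wj} for every $j$ and every $r_k\geqslant K\e$. For $s\geqslant\sigma$ it gives
\begin{equation}\label{iter}
r_{k+1}^s[\nabla w_j]_{x,r_{k+1}}\leqslant\tfrac12r_k^s[\nabla w_j]_{x,r_k}+\fC r_k^s\bigl([G_j]_{x,r_k}+r_k[q_j]_{x,r_k}\bigr).
\end{equation}
Iterating, and filling in the other radii as in Step 1, we obtain
\begin{equation}\label{Mor}
\langle\nabla w_j\rangle_s\leqslant C\bigl(\|\nabla w_j\|_2+\langle G_j\rangle_s+\langle q_j\rangle_{s+1}\bigr),\qquad\sigma\leqslant s\leqslant d/2 .
\end{equation}

Let $j=1$. Only the first term in \eqref{terms} is present. By \eqref{Ho0}, $|G_1|\leqslant C(\omega+|\nabla w|)$ and $\|G_1\|_{\alpha,\e}\leqslant C$. By \eqref{Lp}, \eqref{desc}, and \eqref{Mor},
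\[
\langle\nabla w_1\rangle_\sigma\leqslant C\e^\sigma+C_M\e^{2\sigma}\leqslant(C+1)\e^\sigma
\]
for small $\e$. So $[\nabla w_1]_{x,2\e}\leqslant C$, and \eqref{Sch} gives $\|\nabla w_1\|_{\alpha,\e}\leqslant C_1$ with $C_1$ independent of $M$. We put $M=2C_1$. Both bounds in \eqref{boot} have now been halved.

We fix $\e_0$ accordingly. From now on $\mu$ and $M$ are fixed, and we write $C$ for $C_M$. We claim that, with no further restriction on $\e$,
\begin{equation}\label{Hoj}
\|\nabla w_j\|_{\alpha,\e}\leqslant C,\qquad\langle\nabla w_j\rangle_\sigma\leqslant C\e^\sigma,\qquad j\geqslant0 .
\end{equation}
Indeed, suppose that this holds for all indices less than $j$. Then \eqref{terms} gives
\begin{equation}\label{Gpt}
|G_j|\leqslant C\Bigl(\omega+\sum_{i<j}|\nabla w_i|\Bigr),\qquad\|G_j\|_{\alpha,\e}\leqslant C .
\end{equation}
Now \eqref{Lp}, \eqref{Mor}, and \eqref{Sch} give \eqref{Hoj} for the index $j$.

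\subsection{Existence. Proof of \eqref{m1}, \eqref{m3}, and \eqref{m4}}
Fix $\e\leqslant\e_0$. Let $\tau^*$ be the supremum of those $\tau\in[0,T]$ for which a smooth solution satisfying \eqref{boot} exists for $t\leqslant\tau$. The value $\tau=0$ is admissible. By \eqref{coer}, strong ellipticity holds along such solutions, so they are unique by the local theory.

By \eqref{Hoj}, every $\partial_t^ju$ is bounded in $C^{1,\alpha}(\overline\cO)$ for $t<\tau^*$. Suppose that all $\partial_t^ju$ are bounded in $C^{k,\alpha}$. Write \eqref{P} in nondivergence form and differentiate it $j$ times in $t$. This gives an elliptic system for $\partial_t^ju$. Its coefficients are bounded in $C^{k-1,\alpha}$, and second spatial derivatives occur on its right side only for $\partial_t^iu$ with $i<j$. The Schauder estimates and induction on $j$ bound all $\partial_t^ju$ in $C^{k+1,\alpha}$.

Hence $u$ extends smoothly to $t=\tau^*$, and \eqref{boot} holds there with $\mu/2$ and $M/2$. The Cauchy data at $t=\tau^*$ satisfy all compatibility conditions. If $\tau^*<T$, the local theory continues $u$ smoothly beyond $\tau^*$, and \eqref{boot} persists for a short time. This contradiction shows that $\tau^*=T$.

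Estimate \eqref{m1} follows from \eqref{Hoj}. The function $\e(1-\eta_\e)\chi(x/\e,\nabla u_0)$ and its time derivatives are $O(\e^{1/p})$ in $W^1_p(\cO)$, so \eqref{Lp} gives \eqref{m3}. Finally, \eqref{m4} follows from \eqref{m1}, \eqref{Z}, and \eqref{Lp}.

\subsection{The boundary layer. Proof of \eqref{m5}}

\begin{lemma}\label{surf}
For all $j\geqslant0$, $t\leqslant T$, $x\in\overline\cO$, and $r>0$ we have
\[
\int_{\cO_r(x)}|\nabla w_j|^2\leqslant C\e r^{d-1}.
\]
\end{lemma}

\begin{proof}
For $r\leqslant\e$ this follows from \eqref{Hoj}, and for $r\geqslant R$ from \eqref{Lp}. It remains to show that $\langle\nabla w_j\rangle_s\leqslant C\e^{1/2}$ for $s=1/2$. We prove this, for all $j$, successively for $s=d/2,(d-1)/2,\dots,1/2$. For $s=d/2$ it is contained in \eqref{Lp}.

Suppose that the bound holds with $s+1/2$ in place of $s$, where $s\geqslant1/2$. Extend $w_j$ by zero outside $\cO$. The Poincar\'e inequality on concentric balls gives
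\[
[w_j]_{x,r}\leqslant C\sum_{k\geqslant0,\ 2^kr\leqslant4R}2^kr\,[\nabla w_j]_{x,2^kr}\leqslant C\e^{1/2}r^{-s-1/2},\qquad\e\leqslant r\leqslant R .
\]
Hence $\langle q_j\rangle_{s+1}\leqslant C\e^{1/2}$ for all $j$. Also $\langle\omega\rangle_s\leqslant C\e^{1/2}$. The bound for $s$ now follows from \eqref{Mor} and \eqref{Gpt} by induction on $j$.
\end{proof}

By Morrey's Dirichlet growth theorem, the lemma implies $\|w_j\|_\infty\leqslant C\e^{1/2}$. So $\|q_0\|_\infty\leqslant C\e^{1/2}$.

Fix $x\in\cO$, and let $\ell$ be the largest $r_k$ with $r_k\leqslant\dd(x)/2$. Then $\ell\geqslant\dd(x)/C$. If $\ell<K\e$, estimate \eqref{m5} follows from \eqref{m1}. Otherwise $B_\ell(x)$ does not meet $\Upsilon$, so $|G|+\e|\nabla G|\leqslant C\e$ in this ball. Iterate \eqref{iter} with $j=0$ and $s=\sigma$, starting from the radius $\ell$. Using Lemma~\ref{surf}, we get
\[
[\nabla w]_{x,2\e}\leqslant C(\ell/\e)^\sigma\bigl([\nabla w]_{x,\ell}+\e^{1/2}\bigr)\leqslant C(\e/\ell)^{1/2-\sigma}.
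\]
By \eqref{Sch}, $|\nabla w(x)|$ satisfies the same bound. Since $1/2-\sigma\geqslant1/3$, this and \eqref{Z} prove \eqref{m5}.

\subsection{Proof of \eqref{m2}}
We use the following trace inequality \cite{MZ}. If a nonnegative measure $\nu$ satisfies $\nu(B_r(x))\leqslant Lr^{d-1}$ for all balls, then $\int|\phi|\,d\nu\leqslant c_dL\|\nabla\phi\|_{L_1(\R^d)}$ for $\phi\in C_0^\infty(\R^d)$. Put $m=\omega+|\nabla w|^2+|\nabla w_1|^2$. This function is bounded. By Lemma~\ref{surf} and extension from $\cO$ to $\R^d$,
\begin{equation}\label{tr}
\int_\cO m|\phi|\leqslant C\e\|\phi\|_{W^1_1(\cO)} .
\end{equation}

Write $g^0=g^0(\nabla u_0)$. For $z\in H^2\cap H^1_0$, independent of $t$, define
\[
\mathcal R(t)[z]=\int_\cO\bigl(\overline\rho\,w_2\cdot z+g^0\nabla w\cdot\nabla z\bigr).
\]

\begin{lemma}\label{res}
We have $|\partial_t\mathcal R(t)[z]|\leqslant C\e\|z\|_{H^2(\cO)}$ for $t\leqslant T$.
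\end{lemma}

\begin{proof}
Put $g_\e=a'(P_\e)$. Equation \eqref{weq} can be written as
\begin{equation}\label{weq2}
\rho^\e w_2-\dv g_\e\nabla w=\dv H+h,\qquad H=G+(B_0-g_\e)\nabla w .
\end{equation}
By \eqref{Z} and \eqref{Hoj}, the tensor $B_0-g_\e$ and its time derivative are bounded by $C(\omega+|\nabla w|+|\nabla w_1|)$. Hence $|H|+|\partial_tH|\leqslant Cm$.

We test \eqref{weq2} with $z_\e=z+\e\eta_\e\,\partial_F\chi(x/\e,\nabla u_0)\nabla z\in H^1_0$. We have
\[
\nabla z_\e=\partial_FP(x/\e,\nabla u_0)\nabla z+e,\qquad|e|+|\partial_te|\leqslant C(\omega|\nabla z|+\e|\nabla^2z|).
\]
By \eqref{tr} with $\phi=|\nabla z|^2$, we get $\|e\|_2+\|\partial_te\|_2\leqslant C\e^{1/2}\|z\|_{H^2}$.

Differentiating \eqref{Sigma} in $F$, we obtain
\[
\bigl((g_\e\,\partial_FP-g^0)\nabla z\bigr)_i=\e\partial_k\bigl(\partial_F\Sigma_{ik}(x/\e,\nabla u_0)\nabla z\bigr)+e'_i,
\]
where $|e'|+|\partial_te'|\leqslant C\e(|\nabla z|+|\nabla^2z|)$. The first term on the right is divergence free, and hence orthogonal to $\nabla w$. Therefore
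\[
\mathcal R(t)[z]=\int_\cO\Bigl(\e b^\e\cdot\nabla(w_2\cdot z)-\rho^\e w_2\cdot(z_\e-z)-\nabla w\cdot(e'+g_\e e)-H\cdot\nabla z_\e+h\cdot z_\e\Bigr).
\]

Differentiate this identity in $t$. The first, second, and last terms carry a factor $\e$. In the third term we use the bounds for $e$, $e'$, and $\|\nabla w\|_2+\|\nabla w_1\|_2\leqslant C\e^{1/2}$. The derivative of the fourth term is at most $C\int_\cO m(|\nabla z|+\e|\nabla^2z|)$. By \eqref{tr}, this does not exceed $C\e\|z\|_{H^2}$.
\end{proof}

Fix $t_0\in(0,T]$ and $\psi\in C_0^\infty(\cO;\R^n)$. Let $\zeta$ be the smooth solution of the linear problem
\[
\overline\rho\,\partial_t^2\zeta=\dv g^0\nabla\zeta,\qquad\zeta|_{\partial\cO}=0,\qquad\zeta(t_0)=0,\qquad\overline\rho\,\partial_t\zeta(t_0)=-\psi .
\]
The tensor $g^0$ is smooth, symmetric, and strongly elliptic. So $\|\zeta\|_{H^1}+\|\partial_t\zeta\|_2\leqslant C\|\psi\|_2$ on $[0,t_0]$. Put $Z(t)=-\int_t^{t_0}\zeta$. Integrating the equation from $t$ to $t_0$, we find
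\[
\dv\bigl(g^0\nabla Z\bigr)(t)=\overline\rho\,\partial_t\zeta(t)+\psi-\int_t^{t_0}\dv\bigl((\partial_sg^0)\nabla Z\bigr)\,ds .
\]
The elliptic $H^2$-estimate and the Gronwall lemma give $\|Z(t)\|_{H^2}\leqslant C\|\psi\|_2$.

Since $w$ vanishes for $t\leqslant0$ and $Z(t_0)=0$, integration by parts yields
\[
\int_\cO w(t_0)\cdot\psi=\int_0^{t_0}\mathcal R(t)[\zeta(t)]\,dt=-\int_0^{t_0}(\partial_t\mathcal R)(t)[Z(t)]\,dt .
\]
By Lemma~\ref{res}, $\|w(t_0)\|_2\leqslant C\e$. As $|v-u_0|\leqslant C\e$, we obtain \eqref{m2}. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
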